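\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm}

\title{Vertex enumeration in subexponential total time\\ and its implications for the diameter of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\tight}{tight}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\maketitle

\begin{abstract}
The vertex enumeration problem asks for all vertices of a polytope described by $m$ inequalities in $\R^d$. It is a long-standing open question whether this can be done in time polynomial in the input size and the number $n$ of vertices. For unbounded polyhedra, [Khachiyan, Boros, Borys, Elbassioni and Gurvich, 2008] showed that it cannot, unless P\,=\,NP.

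We give a deterministic algorithm that computes the vertices, the 1-skeleton and the diameter of any polytope in time $(m+n)^{O(\sqrt{m-d})}$, up to a factor polynomial in the encoding length. To our knowledge, this is the first algorithm for general polytopes that is \emph{subexponential} in $m+n$. Under the Exponential Time Hypothesis, no such algorithm exists for the vertices, or for the diameter, of an unbounded polyhedron. Hence, under that hypothesis, both problems are strictly easier for polytopes than for polyhedra.
\end{abstract}

\section{Introduction}
The 1-skeleton of a polytope $P$ is the graph formed by its vertices and edges, and the diameter of $P$ is the largest distance between two nodes of this graph. Given an inequality description of $P$, computing the diameter is hard. Frieze and Teng \cite{FT94} proved weak NP-hardness, and Sanit\`a \cite{S18} proved strong NP-hardness, already for the fractional matching polytope. More recently, Wulf \cite{W25} showed that the problem is $\Pi_2^p$-hard, and Black and Steiner \cite{BS26} showed that it is NP-hard for simple polytopes.

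These reductions use polytopes with exponentially many vertices. They leave open whether the diameter can be computed efficiently when the 1-skeleton is \emph{small}. The obstacle is that we do not know how to find the 1-skeleton efficiently, even in that case. This is the \emph{vertex enumeration} problem, which is the first entry in the list of algorithmic problems in polytope theory of Kaibel and Pfetsch \cite{KP03}. By polarity, it is equivalent to computing the facets of the convex hull of a set of points.

Algorithms for vertex enumeration go back at least to the double description method of 1953 \cite{MRTT53}. Their running time is measured in terms of the input and the output together, and is then called \emph{total time}. Polynomial total time is known for simple polytopes \cite{D83,AF92}, simplicial polytopes \cite{BFM98}, $0/1$ polytopes \cite{BL98}, network polyhedra \cite{P94}, and in fixed dimension \cite{C93}. In general, the standard methods take superpolynomial total time on suitable examples \cite{ABS97,B99}. The general upper bounds known to us come from counting bases or faces. They are exponential in $d$ even for polytopes with $O(d)$ facets and $O(d)$ vertices. On the negative side, Khachiyan, Boros, Borys, Elbassioni and Gurvich \cite{KBBEG08} ruled out polynomial total time for \emph{unbounded} polyhedra, unless P\,=\,NP, and left the case of polytopes open.

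\smallskip
In this paper, we give a subexponential algorithm for all polytopes. Throughout, the input is rational and $L$ denotes its encoding length.

\begin{theorem}
\label{thm:main}
Let $P=\{x\in\R^d: Ax\le b\}$ be a nonempty polytope described by $m$ inequalities, and let $n$ be its number of vertices. The vertices, the 1-skeleton and the diameter of $P$ can be computed deterministically in time
$$(m+n)^{O(\sqrt{m-d})}\cdot \poly(L).$$
\end{theorem}

In particular, the total time is $2^{O(\sqrt N\log N)}\poly(L)$, where $N=m+n$. For a polytope in standard form, with $m$ nonnegative variables and $k\ge 1$ equations, the bound is $(m+n)^{O(\sqrt k)}\poly(L)$, whereas the number of bases can be as large as $\binom mk$.

Theorem \ref{thm:main} follows from a local statement, in which the exponent depends only on how degenerate a vertex is. For a vertex $v$, let $\tight(v)$ be the number of inequalities that are tight at $v$, and let $\deg(v)$ be the number of edges, bounded or not, that contain $v$.

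\begin{theorem}
\label{thm:local}
Let $v$ be a vertex of a full-dimensional polyhedron $P=\{x\in\R^d:Ax\le b\}$ described by $m$ inequalities, and let $\gamma:=\min\{\tight(v),\deg(v)\}-d$. The edges of $P$ that contain $v$ can be listed in time
$$\big(d\,(m+\deg(v))\big)^{\sqrt{2\gamma}}\cdot\poly(L,\deg(v)).$$
\end{theorem}

Boundedness is essential in Theorem \ref{thm:main}. We use the Exponential Time Hypothesis (ETH) in the following form, which is equivalent to the usual one by \cite{IPZ01}: for some $c_0>0$, no algorithm decides 3-SAT with $p$ variables and $q$ clauses in time $O(2^{c_0(p+q)})$.

\begin{theorem}
\label{thm:hard}
Under ETH, there is a constant $c>0$ with the following property. No algorithm computes the vertices, and no algorithm computes the diameter, of every polyhedron $\{y\in\R^m: Ay=b,\ y\ge0\}$ in time $2^{c(m+n)}\poly(L)$, where $n$ is the number of vertices.
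\end{theorem}

The statement about vertices in Theorem \ref{thm:hard} is implicit in \cite{KBBEG08}, and the one about the diameter needs only a small change to their construction. What is new is the separation that Theorems \ref{thm:main} and \ref{thm:hard} give together. It also constrains future hardness proofs: under ETH, a polynomial-time reduction from 3-SAT to checking a vertex list of a polytope must blow up the number of inequalities almost quadratically.

The dependence on $n$ in Theorem \ref{thm:main} cannot be removed either. The diameter of the fractional matching polytope of a graph $(V,E)$ equals $\frac23|V|$ if and only if $V$ can be partitioned into triangles \cite{S18}. Under ETH, the latter problem has no $2^{o(|V|)}$ algorithm on graphs of maximum degree four \cite{RKB13}, and for these graphs $m\le3|V|$.

We do not settle whether polynomial, or even quasi-polynomial, total time is possible. Our bound improves on the enumeration of bases only when $n$ is not too large, for instance when $m=2d$ and $\log n=o(\sqrt d)$.

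\smallskip
Here is an outline of the proof. The edges at a vertex are the extreme rays of a cone, so the task is to decide whether a given list of rays generates that cone. If it does not, some linear functional $h$ is nonnegative on the list and negative somewhere on the cone. We can choose $h$ so that every coordinate used by the list is also used by a listed ray on which $h$ vanishes. We never compute $h$. Instead, we guess rays on which it vanishes and project them out, until an error in the list can be seen by linear algebra.

The number of guesses is controlled by always looking at a ray $r$ of \emph{smallest support}. If $h(r)=0$, we project out $r$, and no choice is involved. Otherwise we guess a ray $s$ with $h(s)=0$ whose support meets that of $r$. Projecting out $s$ shrinks the support of $r$, so few guesses can follow if that support is small. If it is large, then so is the support of $s$, and the projection removes many inequalities at once. Balancing the two effects gives the square root.

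Two of our ingredients are classical. Walking along the 1-skeleton and solving one cone problem per vertex is the adjacency decomposition method (see \cite{BDS09}), and switching to the polar problem is the idea of the primal-dual method \cite{BFM98}. Branching from a smallest set is similar in spirit to the dualization algorithm of Fredman and Khachiyan \cite{FK96}, but our measure of progress is different.

\section{Preliminaries}
We use freely that the following tasks take polynomial time \cite{S86}: finding an optimal vertex of a linear program, computing the affine hull of a polyhedron, and either writing a vector as a nonnegative combination of given vectors or finding a separating functional as in Farkas' lemma.

For $x\in\R^E$ we write $\supp(x):=\{e\in E:x_e\ne0\}$. For a finite list $R$ of vectors, $\cone(R)$ is the set of their nonnegative combinations, with $\cone(\emptyset)=\{0\}$.

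\begin{definition}
An \emph{instance} is a triple $I=(E,U,R)$, where $E$ is a finite set, $U\subseteq\R^E$ is a linear subspace given by generators, and $R$ is a finite list of vectors in the cone
$$K(I):=\{x\in U: x\ge0\}.$$
A vector in $K(I)\setminus\cone(R)$ is called \emph{missing}. The \emph{excess} of $I$ is $\exc(I):=|E|-\dim U\ge0$.
\end{definition}

A nonzero vector $s\in K(I)$ is \emph{extreme} if every $u\in U$ with $\supp(u)\subseteq\supp(s)$ is a multiple of $s$. This can be tested by Gaussian elimination. An instance is \emph{reduced} if no member of $R$ is a nonnegative combination of the other members. In particular, a reduced list contains neither the zero vector nor two multiples of the same vector. To \emph{reduce} an instance, we delete such members one at a time. This does not change $\cone(R)$.

The first lemma describes the kind of error that we can detect directly.

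\begin{lemma}
\label{lem:nonextreme}
If $I$ is reduced and some $s\in R$ is not extreme, then a missing vector exists and can be found in polynomial time.
\end{lemma}

\begin{proof}
Take $u\in U$ with $\supp(u)\subseteq\supp(s)$ that is not a multiple of $s$. Take $\varepsilon>0$ such that $x^{\pm}:=s\pm\varepsilon u\ge0$. We claim that one of $x^+,x^-$ is missing, which we can check by linear programming.

Suppose that both lie in $\cone(R)$. Adding their representations gives $2s=\lambda s+w$, with $\lambda\ge0$ and $w\in\cone(R\setminus\{s\})$. Since $x^+$ is not a multiple of $s$ and all members of $R$ are nonnegative, $w\neq0$. Hence $\lambda<2$, and $s=w/(2-\lambda)$ is a nonnegative combination of the other members of $R$, a contradiction.
\end{proof}

The operation used by our algorithm is the following.

\begin{definition}
Let $s\in R$ be extreme, and let $\pi$ be the projection that deletes the coordinates in $\supp(s)$. The \emph{contraction} of $s$ is the instance
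$$I/s:=\big(E\setminus\supp(s),\ \pi(U),\ \pi(R)\big).$$
\end{definition}

\begin{lemma}
\label{lem:contract}
Let $s\in R$ be extreme. Then:
\begin{itemize}
\item[(a)] $\pi(K(I))=K(I/s)$;
\item[(b)] the kernel of $\pi$ on $U$ is the line spanned by $s$, and therefore $\dim\pi(U)=\dim U-1$ and $\exc(I/s)=\exc(I)-(|\supp(s)|-1)$;
\item[(c)] if $x\in K(I)$ and $\pi(x)$ is missing in $I/s$, then $x$ is missing in $I$.
\end{itemize}
\end{lemma}

\begin{proof}
Clearly $\pi(K(I))\subseteq K(I/s)$. Conversely, let $u\in U$ satisfy $\pi(u)\ge0$. For large $\lambda$ we have $u+\lambda s\in K(I)$, and this vector has the same image as $u$. This proves (a). The first part of (b) is the definition of an extreme vector, and the rest follows by counting dimensions. Part (c) holds because $\pi(\cone(R))=\cone(\pi(R))$.
\end{proof}

\section{A subexponential algorithm for the 1-skeleton}
The core of the paper is the following theorem, which we prove in Sections \ref{sec:cert}--\ref{sec:count}. We derive Theorems \ref{thm:local} and \ref{thm:main} from it in Sections \ref{sec:edges} and \ref{sec:skeleton}.

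\begin{theorem}
\label{thm:cone}
Let $I=(E,U,R)$ be an instance with $\dim U=d$ and $|R|=k$. One can find a missing vector, or decide that there is none, in time $(dk+1)^{\sqrt{2\exc(I)}}$ times a polynomial in the encoding length of $I$.
\end{theorem}

\subsection{Certificates}
\label{sec:cert}
We first define the functional that guides the analysis, and show that it survives the operations of the algorithm.

\begin{definition}
\label{def:cert}
A \emph{certificate} for $I$ is a linear functional $h:U\to\R$ such that
\begin{itemize}
\item[(i)] $h(r)\ge0$ for all $r\in R$;
\item[(ii)] $h(x)<0$ for some $x\in K(I)$;
\item[(iii)] for every $e\in E$ that lies in the support of a member of $R$, there is $s\in R$ with $s_e>0$ and $h(s)=0$.
\end{itemize}
The \emph{width} of $h$ is the minimum of $|\supp(r)|$ over all $r\in R$ with $h(r)>0$. It is $\infty$ if there is no such $r$.
\end{definition}

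\begin{lemma}
\label{lem:exists}
If $I$ has a missing vector, then $I$ has a certificate.
\end{lemma}

\begin{proof}
Let $x$ be missing. By Farkas' lemma, there is a functional $h$ that satisfies (i) and has $h(x)<0$. Suppose that (iii) fails for a coordinate $e$. Then
$$\lambda:=\min\{h(r)/r_e:\ r\in R,\ r_e>0\}$$
is well defined and positive. Replace $h$ by $h'(u):=h(u)-\lambda u_e$. By the choice of $\lambda$, the functional $h'$ satisfies (i), and it satisfies (iii) for $e$. Moreover $h'(x)\le h(x)<0$, because $x_e\ge0$. Every $s\in R$ with $h(s)=0$ has $s_e=0$, and so $h'(s)=0$. Thus (iii) remains true for the coordinates for which it already held. After at most $|E|$ such steps we have a certificate.
\end{proof}

\begin{lemma}
\label{lem:persist}
Let $h$ be a certificate for $I$.
\begin{itemize}
\item[(a)] After reducing $I$, the functional $h$ is still a certificate, and its width has not increased.
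\item[(b)] Let $s\in R$ be extreme with $h(s)=0$. Then $I/s$ has a certificate whose width is at most $|\supp(r)\setminus\supp(s)|$ for every $r\in R$ with $h(r)>0$. In particular, its width is at most that of $h$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), suppose that we delete $r=\sum_j\lambda_jr^j$, where the $r^j$ are other members of $R$ and all $\lambda_j>0$. Conditions (i) and (ii) are not affected. All vectors are nonnegative, so $\supp(r)$ is the union of the sets $\supp(r^j)$. If $h(r)=0$, then $h(r^j)=0$ for all $j$. Hence, for each $e\in\supp(r)$, some $r^j$ can replace $r$ in (iii). If $h(r)>0$, then $h(r^j)>0$ for some $j$, and $|\supp(r^j)|\le|\supp(r)|$. Hence the width does not increase.

For (b), Lemma \ref{lem:contract}(b) shows that $h$ vanishes on the kernel of $\pi$ on $U$. So $h=\bar h\circ\pi$ for a linear functional $\bar h$ on $\pi(U)$. We have $\bar h(\pi(u))=h(u)$ for all $u\in U$, and $\pi(u)_e=u_e$ for all $e\notin\supp(s)$. Therefore (i), (ii) and (iii) carry over to $\bar h$. Finally, if $h(r)>0$, then $\bar h(\pi(r))>0$ and $\supp(\pi(r))=\supp(r)\setminus\supp(s)$.
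\end{proof}

\subsection{Searching for a missing vector}
\label{sec:search}
The algorithm is recursive. Besides an instance, each call receives a number $t\in\{0,1,2,\dots\}\cup\{\infty\}$, which should be read as an upper bound on the width of some certificate. As soon as one call \emph{succeeds}, the whole recursion stops.

\vspace*{.3cm}
\noindent
{\bf Algorithm 1, Search$(I,t)$:} \hrulefill
\begin{enumerate}
\item Reduce $I=(E,U,R)$.
\item If $R=\emptyset$: succeed with a nonzero vector of $K(I)$ if there is one, and return otherwise.
\item If some member of $R$ is not extreme, succeed with the vector given by Lemma \ref{lem:nonextreme}.
\item Let $r\in R$ have smallest support, and set $\tau:=|\supp(r)|$. If $\tau>t$, return.
\item Call Search$(I/r,\,t)$.
\item Fix one coordinate $e\in\supp(r)$. For every $s\in R\setminus\{r\}$ with $s_e>0$, call Search$(I/s,\,\tau-1)$. Then return.
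\end{enumerate}
\vspace*{-.3cm}
\noindent
\hrulefill

\bigskip
The contractions in Steps 5 and 6 are well defined, since all members of $R$ are extreme after Step 3. Each of them lowers $\dim U$ by one, so the recursion terminates. A call that succeeds does so with a missing vector of its own instance.

\begin{lemma}
\label{lem:correct}
If $I$ has a certificate of width at most $t$, then Search$(I,t)$ or one of its descendants succeeds.
\end{lemma}

\begin{proof}
We use induction on $\dim U$. Let $h$ be the certificate. By Lemma \ref{lem:persist}(a), it is still a certificate of width at most $t$ after Step 1.

If $R=\emptyset$, then $K(I)\neq\{0\}$ by condition (ii), and the call succeeds in Step 2. So assume that Step 4 is reached. The call does not return there: either $t=\infty$, or $R$ has a member whose support has size at most $t$. We distinguish two cases.

Suppose that $h(r)=0$. By Lemma \ref{lem:persist}(b), the instance $I/r$ has a certificate of width at most $t$. The inductive hypothesis applies to the call in Step 5.

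Suppose that $h(r)>0$. By condition (iii), there is $s\in R$ with $s_e>0$ and $h(s)=0$, and clearly $s\ne r$. Since $e\in\supp(r)\cap\supp(s)$, we have $|\supp(r)\setminus\supp(s)|\le\tau-1$. By Lemma \ref{lem:persist}(b), the instance $I/s$ has a certificate of width at most $\tau-1$. The inductive hypothesis applies to the call for $s$ in Step 6.
\end{proof}

\subsection{Counting the calls}
\label{sec:count}
We say that a call is \emph{free} if it is made in Step 5, and \emph{paid} if it is made in Step 6.

\begin{lemma}
\label{lem:paid}
Every chain of nested calls that starts at Search$(I,\infty)$ contains at most $\sqrt{2\exc(I)}$ paid calls.
\end{lemma}

\begin{proof}
Suppose that the chain contains $j$ paid calls. Let $\tau_1,\dots,\tau_j$ be the values of $\tau$ at the moments when they are made, in this order.

After the $i$-th paid call the parameter $t$ equals $\tau_i-1$, and free calls do not change it. The next paid call is made only after the test in Step 4 has been passed. Therefore $\tau_{i+1}\le\tau_i-1$.

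Next, we claim that $\tau_j\ge2$. Otherwise $\supp(r)=\{e\}\subseteq\supp(s)$ when the last paid call is made. As $s$ is extreme, $r$ is then a multiple of $s$, which is impossible in a reduced instance. It follows that $\tau_i-1\ge j-i+1$ for all $i$.

The vector $s$ contracted in the $i$-th paid call has $|\supp(s)|\ge\tau_i$, because $r$ has smallest support. By Lemma \ref{lem:contract}(b), this call lowers the excess by at least $\tau_i-1$. Free calls and reductions do not increase the excess, and the excess is never negative. Hence
$$\exc(I)\ \ge\ \sum_{i=1}^j(\tau_i-1)\ \ge\ \frac{j(j+1)}2\ \ge\ \frac{j^2}{2}.\qedhere$$
\end{proof}

\begin{proof} \emph{(Proof of Theorem \ref{thm:cone})}
We run Search$(I,\infty)$. If $I$ has a missing vector, then some call succeeds, by Lemmas \ref{lem:exists} and \ref{lem:correct}.

Conversely, suppose that a call on an instance $I'$ succeeds with a vector $x'$. The instance $I'$ arises from $I$ by reductions and contractions. By Lemma \ref{lem:contract}(a), there is $x\in K(I)$ that agrees with $x'$ on the coordinates of $I'$, and we find one by solving a single linear program. By Lemma \ref{lem:contract}(c), $x$ is missing in $I$.

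It remains to bound the running time. Let $J:=\lfloor\sqrt{2\exc(I)}\rfloor$. A chain of nested calls has length at most $d$, and by Lemma \ref{lem:paid} it contains at most $J$ paid calls. A call is determined by the length of the chain leading to it, together with the position and the contracted vector of each paid call on that chain. There are at most $dk$ choices for a position and a vector. Thus there are at most $(d+1)(dk+1)^J$ calls.

Every instance in the recursion is obtained from $I$ by deleting coordinates and members of the list, so the numbers involved do not grow. Each call therefore takes polynomial time, apart from its recursive calls.
\end{proof}

\subsection{The edges at a vertex}
\label{sec:edges}

\begin{proof} \emph{(Proof of Theorem \ref{thm:local})}
Let $B$ consist of the rows of $-A$ that correspond to the inequalities tight at $v$. The cone $C:=\{g\in\R^d:Bg\ge0\}$ is full-dimensional, and $B$ has rank $d$. The edges of $P$ at $v$ correspond to the extreme rays of $C$, and hence to the $\deg(v)$ vertices of the polytope
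$$Q:=\{g\in C:\ \mathbf 1^TBg=1\}.$$

We maintain a list $G$ of vertices of $Q$, which is initially empty. In each round, we either establish that $\cone(G)=C$, in which case $G$ is complete, or find a vector $h$ such that
\begin{equation}
\label{eq:sep}
h^Tg\ge0\ \text{ for all } g\in G,\qquad\text{and}\qquad h^Tg<0\ \text{ for some } g\in C.
\end{equation}
In the latter case, a vertex of $Q$ minimizing $h^Tg$ is not in $G$, and we add it to $G$. There are at most $\deg(v)+1$ rounds. Each is carried out in one of three ways.

\smallskip
\noindent
\emph{Case 1: $G$ does not span $\R^d$.} Take $h\neq0$ orthogonal to $G$. Since $C$ is full-dimensional, $h$ or $-h$ satisfies (\ref{eq:sep}).

\smallskip
\noindent
\emph{Case 2: $G$ spans $\R^d$ and $|G|\ge\tight(v)$.} Apply Theorem \ref{thm:cone} with $E$ the set of rows of $B$, with $U:=\{Bg:g\in\R^d\}$, and with $R:=\{Bg:g\in G\}$. This instance has dimension $d$ and excess $\tight(v)-d$. The map $g\mapsto Bg$ is injective, so the missing vectors correspond to the points of $C\setminus\cone(G)$. From such a point, Farkas' lemma gives $h$.

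\smallskip
\noindent
\emph{Case 3: $G$ spans $\R^d$ and $|G|<\tight(v)$.} We exchange the roles of rays and inequalities. The map $\Phi(h):=(h^Tg)_{g\in G}$ is injective. Apply Theorem \ref{thm:cone} with $E:=G$, with $U:=\Phi(\R^d)$, and with $R$ the list of the images under $\Phi$ of the rows of $B$. These images are nonnegative because $G\subseteq C$. This instance has dimension $d$ and excess $|G|-d$.

A vector $\Phi(h)$ is missing if and only if $h$ is nonnegative on $G$ and is not a nonnegative combination of the rows of $B$. By Farkas' lemma, this is exactly condition (\ref{eq:sep}). By Farkas' lemma again, such an $h$ exists if and only if $\cone(G)\ne C$.

\smallskip
In Cases 2 and 3 the excess equals $\min\{\tight(v),|G|\}-d\le\gamma$, and the list $R$ has at most $\max\{m,\deg(v)\}$ members. The vertices of $Q$ have encoding length polynomial in $L$. The time bound now follows from Theorem \ref{thm:cone}.
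\end{proof}

\subsection{The whole 1-skeleton}
\label{sec:skeleton}

\begin{proof} \emph{(Proof of Theorem \ref{thm:main})}
We first compute the affine hull of $P$, say of dimension $d'$. If $d'=0$, we are done. Otherwise we rewrite $P$ in coordinates on its affine hull, and drop the inequalities that hold with equality on all of $P$. There are at least $d-d'$ of them. We obtain a full-dimensional polytope in $\R^{d'}$ described by $m'$ inequalities, with $m'-d'\le m-d$.

We find one vertex by linear programming and explore the 1-skeleton, which is connected, by graph search. At each vertex $v$ we list the incident edges by Theorem \ref{thm:local}, and we find the other endpoint of each edge by a ratio test. Since the polytope is bounded, every edge leads to a vertex, and so $\deg(v)\le n-1$. Moreover $\gamma\le m'-d'\le m-d$. The total time is at most
$$\big(d\,(m+n)\big)^{\sqrt{2(m-d)}}\cdot\poly(L,n).$$
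This is within the claimed bound, because $d<m$. The diameter is then obtained by a breadth-first search from each vertex.
\end{proof}

Boundedness was used in this proof to get $\deg(v)\le n-1$. A vertex of an unbounded polyhedron with few vertices can lie on exponentially many unbounded edges, and the next section shows that this is a real obstacle.

\section{Hardness of computing the diameter of unbounded polyhedra}
We use the negative-cycle construction of \cite{KBBEG08}, in the form given in \cite{BEGT11}. Our only change is to add two pairs of parallel arcs, which let us read the answer from the diameter. We include the full argument for completeness.

\begin{proof} \emph{(Proof of Theorem \ref{thm:hard})}
Let $\varphi$ be a 3-SAT formula with $p\ge1$ variables and $q\ge1$ clauses, and let $k\le3q$ be its number of occurrences of literals. We build a directed multigraph $D$ with arc weights $w$. It has nodes $u_0,\dots,u_p$, nodes $c_0,\dots,c_q$ with $c_0=u_p$, a node $z$, and two nodes $a_o,b_o$ for each occurrence $o$. Its arcs are as follows.
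\begin{itemize}
\item For each occurrence $o$, there are arcs $(a_o,b_o)$ and $(b_o,a_o)$, both of weight $-1$. They form a \emph{short cycle}.
\item For each of the two literals of the $i$-th variable, with occurrences $o_1,\dots,o_j$, there is a \emph{literal path} $u_{i-1},a_{o_1},b_{o_1},\dots,a_{o_j},b_{o_j},u_i$. It uses the arcs $(a_o,b_o)$ defined above. Its arcs entering a node $a_o$ have weight $1$, and its last arc has weight $0$. If $j=0$, it is a single arc of weight $0$.
\item For each occurrence $o$ in the $j$-th clause, there is an arc $(c_{j-1},b_o)$ of weight $0$ and an arc $(a_o,c_j)$ of weight $1$.
\item There are two parallel arcs $(c_q,z)$ of weight $0$, and two parallel arcs $(z,u_0)$ of weight $-2$.
\end{itemize}
The number of arcs is $m=5k+2p+4$. Below, all cycles are simple and directed.

\medskip
\noindent
\emph{Claim.} Every negative cycle of $D$ has weight $-2$. There is a negative cycle that is not short if and only if $\varphi$ is satisfiable, and every such cycle passes through $z$.

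\medskip
\noindent
\emph{Proof of Claim.} Short cycles have weight $-2$. Let $Z$ be any other cycle. Each maximal run of consecutive nodes of $Z$ inside a pair $\{a_o,b_o\}$ is one of $(a_o,b_o)$, $(b_o,a_o)$, $(a_o)$ and $(b_o)$. Charge to a run its internal arc, the arc of a literal path by which it enters $a_o$, and the arc $(a_o,c_j)$ by which it leaves, whenever these are present. The four kinds of runs receive weight $0$, $0$, $2$ and $0$, respectively. The only other arcs of nonzero weight are the arcs $(z,u_0)$. Hence $Z$ is negative if and only if it passes through $z$ and has no run $(a_o)$, and in that case its weight is $-2$.

Let $Z$ be such a cycle. Since it has no run $(a_o)$, once it is on a literal path it must follow literal paths until it reaches $u_p$. So it goes from $u_0$ to $u_p=c_0$ along one literal path for each variable. After that it has no run $(b_o)$, since such a run would put it back on a literal path and force a repeated node before $z$ is reached. So, for each clause $j$, it goes from $c_{j-1}$ to $c_j$ through $b_o,a_o$ for some occurrence $o$ in that clause. As $Z$ is simple, these occurrences do not lie on the chosen literal paths. Setting the literals of the chosen paths to false therefore satisfies $\varphi$.

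Conversely, given a satisfying assignment, take the paths of the false literals and one true occurrence in each clause. Closing up through $z$ gives a cycle of weight $-2$. \hfill$\diamond$

\medskip
Consider the polyhedron
$$P_\varphi:=\{y\in\R^m:\ y\ge0,\ \ y\text{ is a circulation in } D,\ \ w^Ty=-2\}.$$
It is the intersection of the cone of nonnegative circulations with a hyperplane that avoids the origin. The extreme rays of this cone are spanned by the incidence vectors of cycles. By the claim, the vertices of $P_\varphi$ are exactly the incidence vectors of the negative cycles.

Suppose that $\varphi$ is unsatisfiable. Then $P_\varphi$ has exactly $k$ vertices, given by the short cycles. Two short cycles are node-disjoint, so the face of $P_\varphi$ supported on their four arcs is the segment between them. Hence the diameter of $P_\varphi$ is at most $1$.

Suppose that $\varphi$ is satisfiable. Take a negative cycle through $z$. The four ways of choosing among the parallel arcs at $z$ give four distinct vertices $y^{11},y^{12},y^{21},y^{22}$, which satisfy $y^{11}+y^{22}=y^{12}+y^{21}$. Thus $y^{11}$ and $y^{22}$ are not adjacent. Hence $P_\varphi$ has more than $k$ vertices, and its diameter is at least $2$.

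Now assume that an algorithm computes the vertices, or the diameter, in time $2^{c(m+n)}\poly(L)$. Run it on $P_\varphi$ for the number of steps that this bound allows when $n=k$. If it does not stop, then $n>k$, and $\varphi$ is satisfiable. If it stops, its output tells us whether $\varphi$ is satisfiable. Since $m+k\le18(p+q)+4$, this decides 3-SAT in time $2^{18c(p+q)}\poly(p+q)$. For $c<c_0/18$, this contradicts ETH.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS97}
D. Avis, D. Bremner, R. Seidel, \emph{How good are convex hull algorithms?}, Computational Geometry, 7:265--301, (1997)

\bibitem{AF92}
D. Avis, K. Fukuda, \emph{A pivoting algorithm for convex hulls and vertex enumeration of arrangements and polyhedra}, Discrete \& Computational Geometry, 8:295--313, (1992)

\bibitem{BS26}
A.~E. Black, R. Steiner, \emph{Finding short paths on simple polytopes}, arXiv:2603.05482, (2026)

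\bibitem{BEGT11}
E. Boros, K. Elbassioni, V. Gurvich, H.~R. Tiwary, \emph{The negative cycles polyhedron and hardness of checking some polyhedral properties}, Annals of Operations Research, 188:63--76, (2011)

\bibitem{B99}
D. Bremner, \emph{Incremental convex hull algorithms are not output sensitive}, Discrete \& Computational Geometry, 21:57--68, (1999)

\bibitem{BDS09}
D. Bremner, M. Dutour Sikiri\'c, A. Sch\"urmann, \emph{Polyhedral representation conversion up to symmetries}, Polyhedral Computation, CRM Proceedings and Lecture Notes 48, (2009)

\bibitem{BFM98}
D. Bremner, K. Fukuda, A. Marzetta, \emph{Primal-dual methods for vertex and facet enumeration}, Discrete \& Computational Geometry, 20:333--357, (1998)

\bibitem{BL98}
M.~R. Bussieck, M.~E. L\"ubbecke, \emph{The vertex set of a 0/1-polytope is strongly $\mathcal P$-enumerable}, Computational Geometry, 11:103--109, (1998)

\bibitem{C93}
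B. Chazelle, \emph{An optimal convex hull algorithm in any fixed dimension}, Discrete \& Computational Geometry, 10:377--409, (1993)

\bibitem{D83}
M.~E. Dyer, \emph{The complexity of vertex enumeration methods}, Mathematics of Operations Research, 8:381--402, (1983)

\bibitem{FK96}
M.~L. Fredman, L. Khachiyan, \emph{On the complexity of dualization of monotone disjunctive normal forms}, Journal of Algorithms, 21:618--628, (1996)

\bibitem{FT94}
A.~M. Frieze, S.-H. Teng, \emph{On the complexity of computing the diameter of a polytope}, Computational Complexity, 4:207--219, (1994)

\bibitem{IPZ01}
R. Impagliazzo, R. Paturi, F. Zane, \emph{Which problems have strongly exponential complexity?}, Journal of Computer and System Sciences, 63:512--530, (2001)

\bibitem{KP03}
V. Kaibel, M.~E. Pfetsch, \emph{Some algorithmic problems in polytope theory}, Algebra, Geometry and Software Systems, pages 23--47, (2003)

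\bibitem{KBBEG08}
L. Khachiyan, E. Boros, K. Borys, K. Elbassioni, V. Gurvich, \emph{Generating all vertices of a polyhedron is hard}, Discrete \& Computational Geometry, 39:174--190, (2008)

\bibitem{MRTT53}
T.~S. Motzkin, H. Raiffa, G.~L. Thompson, R.~M. Thrall, \emph{The double description method}, Contributions to the Theory of Games II, pages 51--73, (1953)

\bibitem{P94}
J.~S. Provan, \emph{Efficient enumeration of the vertices of polyhedra associated with network LP's}, Mathematical Programming, 63:47--64, (1994)

\bibitem{RKB13}
J.~M.~M. van Rooij, M.~E. van Kooten Niekerk, H.~L. Bodlaender, \emph{Partition into triangles on bounded degree graphs}, Theory of Computing Systems, 52:687--718, (2013)

\bibitem{S18}
L. Sanit\`a, \emph{The diameter of the fractional matching polytope and its hardness implications}, Proceedings of FOCS, (2018)

\bibitem{S86}
A. Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley, (1986)

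\bibitem{W25}
L. Wulf, \emph{Computing the polytope diameter is even harder than NP-hard (already for perfect matchings)}, Proceedings of FOCS, arXiv:2502.16398, (2025)

\end{thebibliography}

\end{document}
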